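\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{lemme}[te]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\theoremstyle{remark}
\newtheorem{rque}[te]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sZ}{{}^{*}\mathbb{Z}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\title{Virtually free groups are stable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely generated virtually free group has a stable first-order theory. This extends Sela's theorem for free groups, and applies for instance to $\mathrm{SL}_2(\Z)$ and $\mathrm{GL}_2(\Z)$. The proof does not use quantifier elimination. Instead, we give a geometric condition on a subgroup of a saturated model of the theory, and show that the subgroups satisfying it are elementary.
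\end{abstract}
\maketitle

\section{Introduction}

A group $G$ is \emph{stable} if there is no first-order formula $\varphi(x,y)$ such that, for every $n$, one can find tuples $a_1,\dots,a_n,b_1,\dots,b_n$ in $G$ for which $\varphi(a_i,b_j)$ holds exactly when $i<j$. Equivalently, there is an infinite cardinal $\kappa$ such that the theory of $G$ has at most $\kappa$ types over every set of size $\kappa$ (see \cite{TZ12}).

Sela proved in \cite{Sel13} that free groups and torsion-free hyperbolic groups are stable, and in \cite{Sel10} that a free product of stable groups is stable. The second result covers $\mathrm{PSL}_2(\Z)$, but it says nothing about amalgams over non-trivial finite groups, such as $\mathrm{SL}_2(\Z)$. Nor can one simply pass to a free subgroup of finite index: Halevi and Shelah \cite{HS26} showed that a finite extension of a stable group need not be stable. For general virtually free groups, Andr\'e studied formulas with few alternations of quantifiers. He classified these groups up to $\forall\exists$-equivalence in \cite{And19a}, and described their $\exists\forall\exists$-elementary subgroups in \cite{And19b}.

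Our main theorem concerns all formulas.

\begin{te}\label{main}
Every finitely generated virtually free group is stable.
\end{te}

We deduce it from a criterion for being an elementary subgroup. Let $M$ be a saturated elementary extension of $G$. It acts on a nonstandard tree, and rescaling this tree by an infinite integer gives a real tree. Roughly speaking, a subgroup $A$ of $M$ is \emph{strong} if, at every scale, it contains the elements of $M$ that make its own subtree overlap itself (see Definition \ref{strong}).

\begin{te}\label{elem}
Every strong subgroup of $M$ is an elementary subgroup. In particular, an isomorphism between two strong subgroups that fixes $G$ pointwise preserves all first-order formulas.
\end{te}

The next result says that adding a tuple to a strong subgroup involves only countably many choices. We denote by $\bar A$ the group obtained from $A$ by repeatedly adjoining the centralizers in $M$ of elements of infinite order.

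\begin{te}\label{amalg}
Let $A$ be a strong subgroup of cardinality at most $2^{\aleph_0}$, and let $b$ be a finite tuple in $M$. There is a countable subgroup $R$ containing $G$ and $b$ such that $\la \bar A,R\ra$ is strong and is the amalgamated product $\bar A\ast_{\bar A\cap R}R$.
\end{te}

Theorem \ref{main} follows by counting these amalgams.

\begin{rque}
The proof uses neither Sela's quantifier elimination nor his bound on the number of rigid solutions. So it also gives a new proof of the stability of free groups.
\end{rque}

\begin{rque}
We do not treat all hyperbolic groups with torsion. Apart from the use of a tree, virtual freeness enters through the two assertions of Lemma \ref{rank}.
\end{rque}

Theorem \ref{main} has the following consequence for free groups.

\begin{co}
A finitely generated free group $F$ remains stable when it is expanded by a finite group $K$ of automorphisms and by predicates for finitely many subgroups of finite index.
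\end{co}

Indeed, let $F_0$ be a normal subgroup of finite index in $G=F\rtimes K$, contained in $F$ and in the given subgroups. Let $N$ be a finite faithful $G/F_0$-module. The group $N\rtimes G$ is virtually free. With parameters, it interprets $G$ together with the map $G\to G/F_0$, which is read from the action on $N$. Hence it interprets the expansion of $F$.

\smallskip

Theorem \ref{elem} is proved by induction on formulas. By compactness, a formula for which the theorem is known follows from finitely many conditions. Some are algebraic, and the others describe the geometry at finitely many scales. In Section \ref{one} we reproduce the geometry at one scale by twisting along a splitting. In Section \ref{sec-elem} we solve the algebraic conditions inside any strong subgroup. That process stops because a finitely generated group sees boundedly many scales.

Several ingredients are classical. Twisting by generic elements goes back to Merzlyakov \cite{Mer66} and to Sela's test sequences \cite{Sel03}. Our letter floors are a variant of the legal large extensions of \cite{And19a}, and our centralizer floors are extensions of centralizers as in \cite{MR96}. We rely on the Rips machine and on the shortening argument of Rips and Sela. For the bound on the number of scales, compare \cite{Gui04} and \cite[Section 8]{Oza26}.

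\section{Preliminaries}

\subsection{The nonstandard group}

Virtually cyclic groups are interpretable in $(\Z,+)$, hence stable. From now on, $G$ is finitely generated, virtually free and not virtually cyclic. It acts properly, cocompactly and without inversion on a locally finite tree.

Let $\kappa=2^{\aleph_0}$. Consider the structure consisting of $G$, its tree, $\Z$ and $\mathbb{Q}_p$, with all their relations. We work in an elementary extension that is $\kappa^+$-saturated and whose reducts are strongly $\kappa^+$-homogeneous. The extensions of $G$, of the tree and of $\Z$ are denoted by $M$, $X$ and $\sZ$. The word \emph{definable} refers to this rich structure, with parameters. The words \emph{formula} and \emph{type} refer to the language of groups, with constants for the elements of $G$.

Fix a standard vertex $o$. We write $|g|=d(o,go)$, and $\ell(g)$ for the translation length of $g$. The elements with $|g|$ finite are those of $G$. We shall use the following facts, which follow by transfer from standard properties of $G$.

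\begin{itemize}
\item A torsion subgroup of $M$ is finite and conjugate into $G$. An element of infinite order is hyperbolic, and \emph{axis} will mean the axis of such an element.
\item Let $E(m)$ be the stabilizer of an axis $m$, and let $|m|$ be the least positive translation length in $E(m)$. For a suitable fixed integer $q$, the $q$-th powers of the elements of $E(m)$ form a subgroup $Z_m=\{u_m^n : n\in\sZ\}$. The orientation-preserving elements of $E(m)$ centralize $Z_m$, and the others invert it.
\item Two hyperbolic elements have the same axis if and only if their $q$-th powers commute. Distinct axes $m,m'$ overlap in a length $O(|m|+|m'|)$, and $E(m)\cap E(m')$ is finite.
\item Two conjugate finite tuples have a conjugator whose length is linearly bounded in terms of their lengths.
\end{itemize}

\begin{lemme}\label{near}
There is an integer $c_0$ with the following property. Let $J$ be a segment of infinite length, and let $\Omega$ be a set of elements moving its endpoints by at most $|J|/c_0$. Then either $\Omega$ fixes the midpoint of $J$, or $\Omega$ contains a hyperbolic element and stabilizes its axis.
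\end{lemme}

\begin{proof}
Each element of $\Omega$ acts as a translation on the middle of $J$. Let $g,h\in\Omega$ with $g$ hyperbolic. The commutators $[g^i,h]$ with $i$ small fix the midpoint. If $c_0$ is large, two of them coincide, so $h$ commutes with a non-trivial power of $g$.
\end{proof}

\subsection{Scales}

A \emph{cut} is a convex subgroup $\cc$ of $\sZ$ containing $\Z$. We put $M_\cc=\{g : |g|\in\cc\}$. A positive infinite integer $\lambda$ defines two cuts $o(\lambda)\subset O(\lambda)$, and we denote the corresponding subgroups by $V_\lambda\subset W_\lambda$. The \emph{scale} of $\lambda$ is its archimedean class. We write $\lambda\asymp\mu$ if the scales are equal, and $\mu\ll\lambda$ if $\mu\in o(\lambda)$.

The points of $X$ at distance $O(\lambda)$ from $o$, taken modulo $o(\lambda)$ and with the metric $d/\lambda$, form a real tree $T_\lambda$. The group $W_\lambda$ acts transitively on it, and $V_\lambda$ is the stabilizer of $o$. For $H\le M$, let $T_\lambda(H)$ be the convex hull of $(H\cap W_\lambda)o$. Arcs are always non-degenerate.

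A \emph{periodic line} is the image in $T_\lambda$ of an axis $m$ with $|m|\ll\lambda$. Distinct periodic lines share no arc. If a hyperbolic element of $M$ fixes an arc of $T_\lambda$, its axis is a periodic line containing this arc. So an arc that lies in no periodic line has a finite pointwise stabilizer.

\begin{lemme}\label{overlap}
Let $I,J$ be segments of $T_\lambda$, and let $\delta>0$. Only finitely many periodic lines meet $I$ in a length at least $\delta$. There are only finitely many $g$ such that $gI\cap J$ has length at least $\delta$ and lies in no periodic line.
\end{lemme}

\begin{proof}
The first assertion is clear. Suppose that there are infinitely many such elements $g_n$. Pass to a subsequence along which the induced partial isometries from $I$ to $J$ converge. By Lemma \ref{near}, the elements $g_n^{-1}g_k$ with $n,k$ large stabilize one axis $m$. Since there are infinitely many of them, $m$ is a periodic line. It meets $I\cap g_n^{-1}J$ in an arc, and $m'=g_nm$ does not depend on $n$.

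As $I\cap g_n^{-1}J$ is not contained in $m$, the element $g_n$ sends one of the two germs of $I$ leaving $m$ to one of the two germs of $J$ leaving $m'$. So infinitely many elements of $E(m)$ fix a germ leaving $m$. But these elements form a torsion group.
\end{proof}

\begin{lemme}\label{rank}
Finitely generated subgroups of $M$ are finitely presented. For every finitely generated group $L$ there is a bound, independent of $h:L\to M$, on the number of scales of the translation lengths of the elements of $h(L)$.
\end{lemme}

\begin{proof}
Let $F$ be a free normal subgroup of finite index in $G$. A finitely generated subgroup of ${}^*F$ is a limit group, hence is finitely presented \cite{KM98,Sel01}. This gives the first assertion.

Embed $F$ in $\mathrm{SL}_2(\mathbb{Q}_p)$ as a Schottky group. For $g\in F\setminus\{1\}$, the length $\ell(g)$ is comparable to $-v(\operatorname{tr}g)$, where $v$ is the valuation. The group $h(L)\cap{}^*F$ has boundedly many generators. So its matrix entries lie in a field of bounded transcendence degree over $\mathbb{Q}$. By Abhyankar's inequality, the value group of this field has bounded rank.
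\end{proof}

\subsection{Actions on real trees}

We refer to \cite{Gui08} for graphs of actions and morphisms. A subtree $Y$ is \emph{indecomposable} if, for all arcs $I,J\subset Y$, the arc $J$ is covered by finitely many translates of $I$, consecutive ones sharing an arc. Morphisms preserve this property. If $Y$ shares an arc with a member of an invariant family of subtrees, no two of which share an arc, then $Y$ lies in that member.

\begin{te}[{\cite[Theorem 2.2]{LP97}, \cite[Proposition 1.25]{Gui08}}]\label{LP}
Let a finitely presented group $L$ act on a real tree $T$. Let $o\in T$, and let $S\subset L$ be finite. There are an $L$-tree $T'$, a point $o'$ and an equivariant morphism $f:T'\to T$ such that $f(o')=o$ and $d(o',so')=d(o,so)$ for $s\in S$. The tree $T'$ is a graph of actions whose non-degenerate vertex trees are simplicial, or indecomposable with finitely generated stabilizer.
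\end{te}

\begin{te}[{\cite[Theorem 5.1]{Gui08}}]\label{Gui}
Let a finitely generated group $H$ act minimally and non-trivially on a real tree $Y$, with trivial arc stabilizers. Suppose that $H$ has no free splitting relative to its elliptic subgroups. Then $Y$ is a graph of actions. Each vertex action is simplicial, or has dense orbits on a line, or is dual to an arational measured lamination on a compact $2$-orbifold.
\end{te}

The theorem is stated in \cite{Gui08} for a finite family of elliptic subgroups. By Grushko's theorem, a finite family suffices to forbid free splittings (compare \cite[Lemma 3.2]{And19b}). We may assume that the orbifolds have no mirrors. Indeed, a mirror transverse to the lamination would give an arc stabilizer, and the other mirrors can be absorbed in point stabilizers.

\begin{te}[{\cite[Theorem 5.3]{Hor17}}]\label{Hor}
Let $H=H_1\ast\dots\ast H_k\ast F_n$ be a countable group acting minimally on a real tree $Y$, with trivial arc stabilizers and with each $H_i$ elliptic. Then $Y$ is a limit of simplicial trees with trivial edge stabilizers, in which each $H_i$ is elliptic, and which have equivariant $1$-Lipschitz maps to $Y$.
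\end{te}

\begin{te}[\cite{RS94}, \cite{RW19}]\label{short}
Let $\Sigma$ act on a tree $Y$ with finite kernel $N$, the action of $\Sigma/N$ being dual to an arational measured lamination on a compact conical $2$-orbifold. Let $y\in Y$. There are automorphisms $\alpha_n$ of $\Sigma$, preserving the boundary subgroups up to conjugacy, such that $d(y,\alpha_n(s)y)\to0$ for all $s\in\Sigma$.
\end{te}

Among these automorphisms, those that restrict to a conjugation on every point stabilizer form a subgroup of finite index. After passing to a subsequence and replacing $\alpha_n$ with $\alpha_n\alpha_0^{-1}$, we may assume that the $\alpha_n$ lie in this subgroup.

\begin{te}[{\cite[Theorem 1.2]{EGPS23}}]\label{two}
An arational measured lamination on a surface of finite type, orientable or not, is a limit of weighted two-sided simple closed curves.
\end{te}

The exceptional surfaces excluded in \cite{EGPS23} carry no arational lamination. Measured laminations on a conical orbifold are the same as on the surface obtained by removing its cone points, so the theorem applies to conical orbifolds.

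\section{Strong subgroups}

\subsection{Definition and first properties}

Let $H\le M$. An \emph{$H$-point} is a point of $Ho$, and an \emph{$H$-axis} is the axis of an element of $H$. We put $|\xi|=0$ when $\xi$ is not an axis. When a cut $\cc$ is fixed, $x\lesssim y$ means $x\in O(y)+\cc$.

\begin{de}\label{strong}
The subgroup $H$ is \emph{$\cc$-strong} if the following hold, for all $\lambda\notin\cc$.
\begin{enumerate}[label=(S\arabic*)]
\item If two $H$-axes $m,m'$ are in the same $M$-orbit, then $m'=hm$ for some $h\in H$ with $|h|\lesssim|m|+d(o,m)+d(o,m')$.
\item An element of $M$ sending two distinct $H$-axes to $H$-axes belongs to $H$.
\item Every $H$-axis $m$ is the axis of some $h\in H$ with $\ell(h)\lesssim|m|$. For every $H$-point or $H$-axis $\xi$, there is an $H$-point $y$ with $d(y,m)\lesssim|m|$ and $d(y,\xi)\lesssim d(m,\xi)+|m|+|\xi|$.
\item Every finite $Q\le H$ is conjugated into $M_\cc$ by some $h\in H$ with $|h|\lesssim\max_{g\in Q}|g|$.
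\item Every arc of $T_\lambda(H)$ contains an $H$-point.
\item If $g\in W_\lambda\setminus H$ and $gT_\lambda(H)\cap T_\lambda(H)$ contains an arc, this intersection lies in a periodic line $m$ such that $m$ and $g^{-1}m$ are $H$-axes.
\end{enumerate}
It is \emph{strong} if it contains $G$, is $\Z$-strong, and satisfies:
\begin{enumerate}[label=(S7)]
\item For every $H$-axis $m$, one has $E(m)=(H\cap E(m))Z_m$, and $\{n : u_m^n\in H\}$ is a pure subgroup of $\sZ$ containing $1$.
\end{enumerate}
It is \emph{closed} if it contains $G$, if its finite subgroups are $H$-conjugate into $G$, and if it satisfies (S2), and (S1) without the bound on $|h|$.
\end{de}

The following facts are immediate from the definition. The groups $G$ and $M$ are strong, and strong groups are closed. A closed subgroup of $M_\cc$ is $\cc$-strong. Let $\cc\subset\dd$. If $H$ is $\cc$-strong, then it is $\dd$-strong and $H\cap M_\dd$ is $\cc$-strong. Conversely, if $H$ is $\dd$-strong and $H\cap M_\dd$ is $\cc$-strong, then $H$ is $\cc$-strong. Intersections of strong groups with $M_\cc$, and unions of chains of strong groups, are strong.

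Each instance of the axioms asks for countably many witnesses; for (S6), this is Lemma \ref{overlap}. Hence an infinite subset of a strong group lies in a strong subgroup of the same cardinality. Likewise, an isomorphism between strong groups is a directed union of isomorphisms between countable strong groups.

\begin{lemme}\label{first}
Let $H$ be $\cc$-strong, and let $\lambda\notin\cc$.
\begin{enumerate}[label=(\alph*)]
\item The $H$-points at distance $\lesssim|m|$ from an $H$-axis $m$ form one orbit of $H\cap E(m)$, up to an error $\lesssim|m|$.
\item If $T_\lambda(H)$ shares an arc with a periodic line $m$, then $m$ is an $H$-axis and $m\subset T_\lambda(H)$.
\item Let $\dd\supset\cc$. If $r\in M_\dd\setminus H$ sends an $H$-axis $m$ to an $H$-axis, then both are axes of $H\cap M_\dd$.
\end{enumerate}
\end{lemme}

\begin{proof}
For two such points $h_1o,h_2o$, apply (S1) to $h_1^{-1}m$ and $h_2^{-1}m$. This gives (a). For (b), consider a hyperbolic element fixing the arc. It lies in $H$, or (S6) applies to it; in both cases $m$ is an $H$-axis. By (S5), (S3) and (a), the group $H$ contains a translation of scale $\lambda$ along $m$.

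For (c), suppose that $\mu=|m|+d(o,m)$ is not in $\dd$. If $|m|\asymp\mu$, then $r$ sends $m\subset T_\mu(H)$ into $T_\mu(H)$, contradicting (S6). Otherwise it does so for the segment from $o$ to $m$. By (S6), it sends a second $H$-axis to an $H$-axis, contradicting (S2).
\end{proof}

\subsection{A combination theorem}

Let $P,R$ be $\cc$-strong, and put $K=P\cap R$, $D=\la P,R\ra$ and $V=M_\cc$. An \emph{$R$-object} is an $R$-axis that is not a $P$-axis, or a set $rPo$ with $r\in R\setminus K$.

For a cut $\dd\supset\cc$, let $X/\dd$ be obtained by identifying the points at distance in $\dd$. The positive integers outside $\dd$ define a uniform structure on it. A \emph{$\dd$-gap} of $P$ is a point of the completion of $Po/\dd$ that is not in $Po/\dd$. A set $\xi$ \emph{adheres} to the gap if the gap lies in its closure and $|\xi|\in\dd$. Consider the following hypotheses.

\begin{enumerate}[label=(H\arabic*)]
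\item One of the groups $P\cap V$ and $R\cap V$, denoted by $B$, contains the other.
\item An element of $R$ sending a $P$-axis to a $P$-axis lies in $K$. Every common axis $m$ of $P$ and $R$ is at distance $\lesssim|m|$ from a $K$-point.
\item One has $g\in PR$ whenever $g$ sends two distinct $R$-axes to $P$-axes, or $gT_\lambda(R)\cap T_\lambda(P)$ contains an arc lying in no periodic line, with $\lambda\notin\cc$.
\item Let $\xi$ be an $R$-object. There is an $R$-point $y$ such that $d(y,z)\lesssim d(z,z')+|\xi|$ for all $z\in Po$ and $z'\in\xi$, and such that $d(y,\xi)\lesssim|\xi|$ if $\xi$ is an axis. If the numbers $d(z,z')+|\xi|$ have a least element for $\lesssim$, it is attained with $z\in Ko$, and with $z'\in rKo$ if $\xi=rPo$.
\item If an $R$-object adheres to a gap of $P$, then no $P$-axis adheres to this gap. Nor does any translate of an $R$-object by an element of $P\setminus K$.
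\end{enumerate}

\begin{rque}\label{transv}
By (H2), (S6) and Lemma \ref{first}, an $R$-object $\xi$ shares no arc with the trees of $P$ at scales $\lambda\gg|\xi|$ outside $\cc$. So two pairs $(z,z')$ and $(w,w')$ in $Po\times\xi$ satisfy $d(z,w)\lesssim d(z,z')+d(w,w')+|\xi|$. In particular, (H4) holds for $\xi$ as soon as the least distance is attained at $R$-points as required. For the same reason, an $R$-object at distance in $\dd$ from a $P$-point adheres to no $\dd$-gap.
\end{rque}

\begin{te}\label{comb}
Assume \emph{(H1)--(H5)}. Then $D=P\ast_KR$, the group $D$ is $\cc$-strong, and $D\cap V=B$. For a $P$-axis $m$, one has $D\cap E(m)=P\cap E(m)$. For an $R$-axis $m$ that is not $R$-conjugate to a $P$-axis, one has $D\cap E(m)=R\cap E(m)$. If $B$ is strong and $P,R$ satisfy \emph{(S7)}, then $D$ is strong.

Assume in addition that no $R$-object adheres to a gap. Then $D\cap M_\dd=\la P\cap M_\dd,R\cap M_\dd\ra$ for all $\dd\supset\cc$. Moreover, if $\lambda\notin\cc$ and $T_\lambda(P)\cap T_\lambda(R)=T_\lambda(K)$, the action on $T_\lambda(D)$ is determined by the actions on $T_\lambda(P)$ and $T_\lambda(R)$.
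\end{te}

The proof is postponed to Section \ref{proofcomb}. We first give three applications, in which no $R$-object adheres to a gap.

\subsection{Floors and towers}

A finite subgroup $Q\le G$ is \emph{thick} if $Z_G(Q)$ is not virtually cyclic and $Q$ is the pointwise stabilizer of the minimal subtree of $Z_G(Q)$. A \emph{$Q$-letter} of length $\lambda$ is a family $(t_r)$ in $Z_M(Q)$, indexed by the dyadic rationals of $(0,1]$, with the following two properties in $T_\lambda$.
\begin{itemize}
\item The segment $I=[o,t_1o]$ has length $1$, and $t_ro$ is its point at distance $r$ from $o$.
\item If $gI\cap I$ contains an arc, then $g\in Q$.
\end{itemize}
The letter is \emph{transverse} to $H$ if no translate of $T_\lambda(H)$ shares an arc with $I$.

There is no cancellation in reduced words in the elements $t_r^{-1}t_{r'}$ given by a subdivision of $I$. Hence $R=\la Q,t_r\ra$ is the direct product of $Q$ and the free group on the $t_r$, and $R/Q$ acts freely on $T_\lambda(R)$. Every overlap of this tree with itself comes from $R$. It follows that $R$ is $o(\lambda)$-strong and satisfies (S7).

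\begin{lemme}\label{letters}
\begin{enumerate}[label=(\alph*)]
\item An arc of $T_\lambda$ lying in no periodic line has the form $g[o,\tau o]$, where $\tau\in Z_M(Q)$, the group $Q$ is thick, and $gQg^{-1}$ is the pointwise stabilizer of the arc.
\item Let $Q$ be thick. There are $Q$-letters of any infinite length that are transverse to a given countable group. There are also $Q$-letters that are limits of families in $G$.
\end{enumerate}
\end{lemme}

Here and below, a \emph{limit} of a sequence of tuples is a tuple that has every property, definable over the countable set of parameters under consideration, shared by almost all terms of the sequence.

\begin{proof}
(a) The stabilizer of the arc is finite, and it fixes a segment of $X$ representing the arc. After translating, it is a subgroup $Q\le G$. The centralizer of $Q$ acts cocompactly on the fixed subtree of $Q$, which gives $\tau$. It is not virtually cyclic, since the arc is not periodic. Its minimal subtree contains the arc, so $Q$ is thick.

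(b) Choose a hyperbolic $a\in Z_G(Q)$ whose axis has the smallest pointwise stabilizer $N$. Let $g\in Z_G(Q)$ move this axis. For $n$ large, the axis of $a^nga^ng^{-1}$ has pointwise stabilizer contained in $N\cap gNg^{-1}$. So $Z_G(Q)$ normalizes $N$, and $N=Q$. Take a hyperbolic $b\in Z_G(Q)$ with another axis. For $k,e$ infinite, put
\[t_1=\prod_{i=1}^{k}a^{(k+i)e}b^{e},\]
and let the $t_r$ be suitable initial subproducts.

The lengths of the $a$-blocks differ by infinite amounts, and exceed those of the $b$-blocks. So an element that makes $I$ overlap itself sends several consecutive $a$-blocks to themselves. It has finite order and fixes most of an $a$-block, so it lies in $Q$.

Any length $\lambda$ is obtained by choosing $k$ with $k^2\ll\lambda$ and adjusting $e$. There are uncountably many scales for $k$, and they give letters that do not overlap one another. All but countably many of these are transverse to a given countable group. Finally, $k$ and $e$ may be limits of standard integers.
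\end{proof}

\begin{lemme}\label{floors}
Let $D$ be a $\cc$-strong group containing $G$.
\begin{enumerate}[label=(\alph*)]
\item Let $R$ be the group of a $Q$-letter of length $\lambda\notin\cc$ transverse to $D$. Then Theorem \ref{comb} applies to $(D,R)$, with the cut $o(\lambda)$.
\item Let $m$ be a $D$-axis with $|m|,d(o,m)\in\cc$. Let $D\cap E(m)\le\hat E\le E(m)$. Suppose that $\hat E\cap M_\cc\subset D$, and that the translation lengths of $\hat E$ form a divisible group modulo $\cc$. Then Theorem \ref{comb} applies to $(\hat E,D)$.
\end{enumerate}
\end{lemme}

\begin{proof}
(a) Hypotheses (H1) and (H3) follow from transversality. Suppose that $r\in R\setminus Q$ sends a $D$-axis to a $D$-axis. By Lemma \ref{first}(c), these are axes of $D\cap W_\lambda$. Then $[o,ro]$ is covered by $T_\lambda(D)$, $rT_\lambda(D)$ and possibly a periodic line, which is impossible. This proves (H2). For $r\notin Q$, the segment $[o,ro]$ is the bridge between $T_\lambda(D)$ and $rT_\lambda(D)$. Every $R$-axis has period of scale $\lambda$. So (H4) and (H5) follow from Remark \ref{transv}.

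(b) The group $\hat E$ is $\cc$-strong and has only one axis, so (H1)--(H3) are clear. By (S3) and Lemma \ref{first}(a) for $D$, the distance from $m$ to another $D$-axis is attained, up to $\lesssim$, at $D$-points as required in (H4). Remark \ref{transv} gives (H4) and (H5).
\end{proof}

Let $D$ be strong. The group in (a) is a \emph{letter floor} over $D$.

Now let $m$ be a $D$-axis, which we may conjugate by (S3) so that $d(o,m)\in O(|m|)$. Put $u=u_m$. Let $N\in\sZ$ with $u^N\notin D$, and let $Y$ be the pure closure of $\Z+\Z N$ in $\sZ$. Then (b) applies to $\hat E=(D\cap E(m))u^Y$ with the cut $O(|m|)$. We call $\la D,\hat E\ra$ a \emph{centralizer floor} over $D$.

Floors are strong. Their isomorphism type over $D$ depends only on $Q$, or on $u$ and the residues of $N$ modulo the standard integers. A morphism $\sigma:D\to M$ fixing $G$ extends to a letter floor by sending the $t_r$ to arbitrary elements of $Z_M(Q)$. It extends to a centralizer floor by sending $u^{(N-r)/k}$ to $\sigma(u)^{(N'-r)/k}$, where $N'$ is any integer with the same residues as $N$.

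A \emph{tower} over $D$ is the union of a continuous well-ordered chain of floors starting at $D$. A strong group is \emph{full} if it contains $E(m)$ for each of its axes $m$. The smallest full group $\bar D$ containing $D$ is a tower of centralizer floors over $D$.

We say that a formula is \emph{invariant} if it is preserved by the isomorphisms between countable strong subgroups that fix $G$.

\begin{lemme}\label{elim}
Let $D$ be countable and strong, and let $\psi$ be an invariant formula with parameters in $D$. If $\psi$ has a solution in a countable tower over $D$, it has a solution in $D$. For a single floor, a solution is obtained by replacing the $t_r$ with elements of $G$, or $N$ with a standard integer.
\end{lemme}

\begin{proof}
By induction, it suffices to treat one floor. Take a letter that is a limit of families in $G$. Its length is infinitesimal compared with all infinite lengths in $D$, so it is transverse to $D$. Similarly, take an infinite $N$ that is a limit of standard integers and has the given residues. In both cases we get a floor isomorphic to the given one over $D$. The image of the solution satisfies $\psi$, and hence so do infinitely many of its approximations.
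\end{proof}

\subsection{Enlarging a strong group below a cut}

Let $A$ be strong, let $V=M_\cc$, and let $A\cap V\le B\le V$. We say that $A$ is \emph{$B$-full} if $B\cap E(m)\subset A$ for every axis $m$ of $A\cap V$.

\begin{lemme}\label{below}
\begin{enumerate}[label=(\alph*)]
\item If $B$ is closed and $A$ is $B$-full, Theorem \ref{comb} applies to $(A,B)$.
\item If $B$ is strong, then $\la A,B\ra$ contains a $B$-full tower $A^+$ over $A$ with $A^+\cap V\subset B$. The group $\la A,B\ra=A^+\ast_{A^+\cap V}B$ is strong, and meets $V$ in $B$. Every morphism $B\to M$ fixing $A\cap V$ extends to $\la A,B\ra$ by the identity on $A$.
\end{enumerate}
\end{lemme}

\begin{proof}
(a) Here $K=A\cap V$. If $r\in B\setminus A$ sent an $A$-axis $m$ to an $A$-axis, both would be $K$-axes by Lemma \ref{first}(c). Then (S1) would give $r\in K(B\cap E(m))=K$. This proves (H2). Hypothesis (H3) follows from (S3) for $A$ and (S2) for $B$. All $B$-objects pass at distance in $\cc$ from $o$, which gives (H4) and (H5).

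(b) As long as the current group is not $B$-full, add a centralizer floor with $u^N\in B$. By the last part of Theorem \ref{comb}, the intersection with $V$ stays inside $B$. This gives $A^+$, to which (a) applies.

We extend the morphism $\sigma$ one floor at a time. If $m$ is not conjugate to an $A$-axis, then $\hat E\subset B$ and there is nothing to check. Otherwise $\sigma(u)$ is hyperbolic, with axis $m'$ say. The images of the new elements $u^n\in B$ are $q$-th powers in $E(m')$, so they lie in $Z_{m'}$. They therefore satisfy the required relations with the image of the old stabilizer of $m$.
\end{proof}

\subsection{Proof of Theorem \ref{comb}}\label{proofcomb}

Let $\mathcal G$ be the bipartite graph whose vertices are the cosets $dP$ and $dR$, and whose edges are the cosets $dK$, for $d\in D$. The points, axes and trees of $dH$ are the translates by $d$ of those of $H$. By (S2), (S6), (H3) and Lemma \ref{first}, two distinct non-adjacent vertices have at most one common axis, and an arc shared by their trees lies on a periodic line that is a common axis. By (H2), two $P$-vertices with a common neighbour have no common axis.

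\medskip\noindent\emph{Step 1: chains.}
We consider reduced paths in $\mathcal G$ of two kinds.
\begin{itemize}
\item An embedded path with at least two vertices, with an \emph{end} at each extremity. An end is a point of an extremal $P$-vertex, or an axis of an extremal vertex. In the second case it must be an axis of no other vertex of the path, except that the two ends may be equal.
\item A bi-infinite path translated by some $d\in D$. A cycle counts as such a path, with $d=1$.
\end{itemize}
We assume that the path is \emph{clean}, in the following sense. Two distinct non-consecutive vertices are never adjacent. They share an axis only if it is both ends, or if they are the two neighbours on the path of a $P$-vertex having this axis.

Let $\xi_0,\dots,\xi_n$ list, in order, the first end, the point sets of the $P$-vertices, and the last end. In the periodic case, list only the $P$-vertices. A \emph{configuration} is a choice of points $y_i\in\xi_i$, equivariant in the periodic case. Its \emph{size} is $\Delta=\max d(y_i,y_{i+1})$. Put $\delta=d(\xi_0,\xi_n)+|\xi_0|+|\xi_n|$ in the finite case, and $\delta=\ell(d)$ in the periodic case.

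\smallskip
\noindent\textbf{Claim.} \emph{There is a configuration of size $\lesssim\delta$.}
\smallskip

Take $\lambda\notin\cc$ with $\lambda\gg|\xi_0|+|\xi_n|$, and a configuration of size $O(\lambda)$. Translate it near $o$, and let $Y_i$ be the closure of the convex hull of $\xi_i$ in $T_\lambda$.

Suppose that $\xi_i$ and $\xi_{i+1}$ are linked through an $R$-vertex. Then $Y_i$ and $Y_{i+1}$ share no arc. If they are disjoint, their bridge lies in the tree of that $R$-vertex, by (H4) and Remark \ref{transv}. If instead $\xi_0$ belongs to a $P$-vertex, then $Y_0$ meets $Y_1$ by (S3), and similarly at the other end. Join the successive bridges by segments inside the $Y_i$, starting and finishing with shortest segments to the ends.

No two of these segments share an arc, since the path is clean. The only case to check is that of two bridges adjacent to a $P$-vertex and overlapping in one of its axes. By (H2) and Lemma \ref{first}, this line then lies in the tree of the $P$-vertex, so neither bridge runs along it. Likewise, no segment shares an arc with $Y_0$ or $Y_n$. Hence
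\begin{equation}\label{geod}
\text{\parbox{.8\textwidth}{the concatenation is a geodesic. In the finite case, it is the bridge between $Y_0$ and $Y_n$, and is degenerate if they meet.}}
\end{equation}

Suppose that the claim is false, and apply this with $\lambda=\Delta$. Then $Y_0$ meets $Y_n$, or $d$ is elliptic in $T_\lambda$. So the geodesic is degenerate, and all the $Y_i$ have a common point. By (S5), there is a configuration of size at most $\Delta/2$.

Let $\dd$ be the cut of integers that are infinitesimal compared with all sizes. It contains $\cc$ and $\delta$, and it contains no size. Two configurations of size at most $\Delta$ are at distance at most $10\Delta$ from each other: otherwise, two consecutive sets linked through an $R$-vertex would share an arc at some scale. So the points $y_i$ form Cauchy nets modulo $\dd$ as the size decreases.

If each of these nets converges in its $P$-vertex, we get a configuration of size in $\dd$, which is absurd. Otherwise some $\xi_i$ has a gap to which $\xi_{i-1}$ and $\xi_{i+1}$ both adhere. As the path is reduced, this contradicts (H5). The claim is proved.

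We note a consequence of (H4) and Remark \ref{transv}. Suppose that a configuration has size in a cut $\dd\supset\cc$, and that the periods of the ends are in $\dd$. Then every vertex of the path has a point at distance in $\dd$ from the configuration. So does every edge, provided that the least distances in (H4) exist. This is the case when $\dd=\cc$. It is also the case when no $R$-object adheres to a gap, by the same argument with Cauchy nets.

\medskip\noindent\emph{Step 2: $\mathcal G$ is a tree.}
Call a cycle \emph{bad}. Also call a reduced path bad if its extremal vertices share an axis $m$ that is not an axis of all its vertices. Suppose that a bad cycle or path exists. Choose one with the fewest vertices, a cycle if possible. By minimality and (H2), it is clean, where a path is given $m$ as both ends.

For a cycle, or for a path with $|m|\in\cc$, Step 1 gives points on all the edges at mutual distances in $\cc$. By (H1), one of the two factors meets $V$ inside $K$. A vertex of this type cannot lie between two distinct edges of the path. This rules out cycles. A path must have exactly one interior vertex, and its extremal vertices are of this type. Their short translations along $m$ then lie in the edge groups. So $m$ is an axis of the interior vertex, a contradiction.

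For a path with $|m|\notin\cc$, Step 1 shows that the trees of both extremal vertices contain $m$ at the scale $|m|$. This is not a periodic line, so these vertices are equal or adjacent, a contradiction.

Hence $\mathcal G$ is a tree, which means that $D=P\ast_KR$. The vertices having a given axis $m$ form a connected set, the \emph{cylinder} of $m$. It is empty, or a single $R$-vertex, or a star centred at a $P$-vertex. The group $D\cap E(m)$ fixes the centre of a non-empty cylinder, which gives the assertions about these groups.

All reduced paths are now clean. The end of Step 1 gives $D\cap V=B$ and the formula for $D\cap M_\dd$. By \eqref{geod}, every segment of $T_\lambda(D)$ is covered by the closures of finitely many trees of vertices. This gives (S5) for $D$, and the last assertion of the theorem.

\medskip\noindent\emph{Step 3: axioms \emph{(S3)} and \emph{(S4)}.}
Suppose that $m$ has a non-empty cylinder, and that $\xi$ is a point or has a non-empty cylinder. If they belong to a common vertex, use (S3) in that vertex. Otherwise apply the claim to the shortest path between them. Then (S3) for $P$, or (H4), gives the point $y$.

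Any other $D$-axis $m$ is the axis of an element $d$ that is hyperbolic in $\mathcal G$. The claim gives a $D$-point $y$ with $d(y,dy)\lesssim\ell(d)$. Since $D\cap V=B$, we have $\ell(d)\notin\cc$. At scales $\lambda\gg|m|$, no tree of a vertex shares an arc with $m$, by Lemma \ref{first}(b). Hence $|m|\asymp\ell(d)$, and no segment between $D$-points runs along $m$ at such a scale. The remaining cases of (S3) follow.

Let $Q\le D$ be finite, and let $v$ be the vertex fixed by $Q$ that is closest to the vertex $P$. If $v\neq P$, then $v$ lies on the path from $P$ to $gP$ for some $g\in Q$. By Step 1, $v$ has a point at distance $\lesssim|g|$ from $o$. So (S4) for $D$ follows from (S4) for $v$.

\medskip\noindent\emph{Step 4: the remaining axioms.}
Let $g\notin D$. Call $m$ \emph{matched} if $m$ and $gm$ are $D$-axes, and \emph{well matched} if both have non-empty cylinders. By (S6) for $P$ and $R$, and by (H3), every arc of $T_\lambda(D)\cap g^{-1}T_\lambda(D)$ has a subarc on a well matched periodic line.

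Suppose that distinct axes $m_1,m_2$ are matched, and put $\lambda=d(m_1,m_2)+|m_1|+|m_2|$. By (S3), we may multiply $g$ by elements of $D$ so that $|g|\lesssim\lambda$ and the four axes pass at distance $\lesssim\lambda$ from $o$. If $\lambda\in\cc$, then (S2) for $B$ gives $g\in B$, which is false.

So $\lambda\notin\cc$. The intersection above contains $m_i$ if $|m_i|\asymp\lambda$. If both periods are infinitesimal, it contains the bridge between $m_1$ and $m_2$. In either case we find a well matched line $m_3\neq m_1,m_2$. If $m_1$, say, is not well matched, then $|m_1|\notin\cc$. So some translation $u\in D$ along $m_1$ has $gug^{-1}\in D$. Then $m_3$ and $um_3$ are distinct and well matched.

We may therefore choose $m_1,m_2$ well matched, and minimizing the sum of the distances in $\mathcal G$ between the cylinders of $m_1,m_2$ and between those of $gm_1,gm_2$. If $|m_i|\asymp\lambda$, then $g$ makes two trees of vertices overlap along $m_i$, so $g\in D$. Otherwise $m_3$ runs along the bridge. By \eqref{geod}, its cylinder meets the path between those of $m_1$ and $m_2$, and likewise for $gm_3$. The sums for $(m_1,m_3)$ and $(m_3,m_2)$ add up to at most the minimum, so the minimum is zero. Then (S2) for $P$ or $R$, or (H3), gives $g\in D$.

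This contradiction proves (S2). As at most one line is matched, (S6) follows.

For (S1), use (S3) to bring both axes near $o$, and take a conjugator of length $\lesssim|m|$. If $|m|\in\cc$, use (S1) for $B$. Otherwise the conjugator lies in $D$ by (S6).

Finally, suppose that $m$ has an empty cylinder. Then $D\cap E(m)$ contains no element of infinite order fixing a vertex of $\mathcal G$, so it is virtually cyclic. By (S6), once $m$ is brought near $o$, this group contains all elements of $E(m)$ of length $\lesssim|m|$. So (S7) holds for $m$, and it passes from $P$ and $R$ to $D$. \qed

\section{Approximation at one scale}\label{one}

In this section we fix $\lambda$, and write $T,W,V$ for $T_\lambda,W_\lambda,V_\lambda$. We also fix a countable strong group $A$.

\subsection{Surface trees}

A \emph{surface subgroup} is a subgroup $\Sigma\le W$ whose action on its minimal subtree is as in Theorem \ref{short}. This subtree is a \emph{surface tree}. It is indecomposable.

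Suppose that a finitely generated group $H\le W$ acts indecomposably on a subtree $Y$ that is not a periodic line. Then $Y$ shares no arc with a periodic line. Choose an arc of $Y$ whose finite stabilizer $N\le W$ is largest. By indecomposability, $N$ is the stabilizer of every arc of $Y$. The group $H$ is not virtually abelian, since otherwise $Y$ would be an axis with infinitesimal period. So, by Theorem \ref{Gui},
\begin{equation}\label{surf}
\text{\parbox{.8\textwidth}{if $H/(H\cap N)$ has no free splitting relative to its elliptic subgroups, then $H$ is a surface subgroup.}}
\end{equation}

\begin{lemme}\label{maxsurf}
Every surface tree lies in a maximal one. Distinct maximal surface trees share no arc, and the stabilizer in $W$ of each of them is a surface subgroup.
\end{lemme}

\begin{proof}
Suppose that the trees of two surface subgroups $\Sigma_1,\Sigma_2$ share an arc $J$. They have the same arc stabilizer $N$. We add $N$ to both groups and work modulo $N$. The group $H=\la\Sigma_1,\Sigma_2\ra$ acts indecomposably on its minimal subtree. Suppose that it splits freely relative to its elliptic subgroups. Each $\Sigma_i$ fixes a vertex of the splitting, so $H=\Sigma_1\ast\Sigma_2$.

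By indecomposability, there are finite sets $S_i\subset\Sigma_i\setminus\{1\}$ such that each point of $J$ is sent into $J$ by at least two elements of $S_i$. So each $z\in J$ is sent into $J$ by at least $2^n$ reduced words of length $n$, all intermediate images being in $J$. Each step has the form $x\mapsto\pm x+c$, with $c$ in a finite set. So the number of images of $z$ is polynomial in $n$, and $z$ has a non-trivial stabilizer. But only countably many points have one. Hence $H$ is a surface subgroup, by \eqref{surf}.

A finitely generated subgroup of infinite index in an orbifold group splits freely relative to its elliptic subgroups. So $\Sigma_i$ has finite index in $H$. The Euler characteristics of hyperbolic $2$-orbifolds are bounded away from zero, so $\Sigma_1$ lies in a maximal surface subgroup $\Sigma$ with arc stabilizer $N$. If $g$ makes the tree of $\Sigma$ overlap itself, then $g$ normalizes $\Sigma$. So \eqref{surf} applies to $\la\Sigma,g\ra$, and $g\in\Sigma$.
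\end{proof}

\subsection{Resolutions}

Let $\hat A$ be generated by $A\cap W$, by $V$, and by the groups $E(m)\cap W$ for all periodic lines $m$ through $o$. It is a tower of centralizer floors over $\la A\cap W,V\ra$, so it is strong. By (S1), (S3) and (S6), distinct translates of $T(\hat A)$ share no arc, and $\hat A$ is the stabilizer of $T(\hat A)$. Every periodic line lies in such a translate.

All the points of the periodic lines of $T(\hat A)$ are $\hat A$-points. So any other point $z\in T(\hat A)$ that is not an $\hat A$-point has a finite stabilizer in $\hat A$. By (S4) and (S5), this stabilizer fixes arbitrarily short arcs from $z$ to $\hat A$-points. These arcs lie in no periodic line.

Let $\mathcal Y$ consist of the translates of $T(\hat A)$, and of the maximal surface trees contained in none of them. Distinct members of $\mathcal Y$ share no arc.

\begin{prop}\label{resol}
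Let $L\le W$ be finitely generated, let $S\subset L$ be finite, and let $\eta>0$. There is a bipartite simplicial $L$-tree with finite quotient, whose vertices are called \emph{nodes} and \emph{pieces}, with a base node $x_0$. There is an equivariant map $f$ sending nodes to points of $T$, with $f(x_0)=o$, and sending each piece to a subtree containing the images of its neighbours. They have the following properties.
\begin{enumerate}
\item The image of a piece is a member of $\mathcal Y$, or an arc lying in no periodic line. In the second case the piece has two neighbours, sent to the endpoints and fixed by its stabilizer.
\item For $s\in S$, the path in $T$ through the images of the nodes of $[x_0,sx_0]$ has length at most $d(o,so)+\eta$.
\item If $s\in S$ fixes $o$, it fixes $x_0$. If $[o,so]$ is an arc in some $Y\in\mathcal Y$, then $[x_0,sx_0]$ contains only one piece, with image $Y$.
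\end{enumerate}
\end{prop}

\begin{proof}
Apply Theorem \ref{LP}. Subdivide the simplicial parts of $T'$ so that there is no inversion, $f$ is isometric on edges, and the segments $[o',so']$ contain no partial edge.

Let $Y$ be an indecomposable vertex tree, with stabilizer $H$. If $f(Y)$ shares an arc with a member of $\mathcal Y$, it lies in that member. Suppose that it does not. The arcs of $Y$ have finite stabilizers, so they all have the same stabilizer $N$, as above. Take a maximal free splitting of $H/N$ relative to its elliptic subgroups.

Suppose that some factor is not elliptic. By Theorem \ref{Gui}, it contains a subgroup acting on a subtree of $Y$ with dense orbits on a line, or as an orbifold group. The image of this subtree is a periodic line, or a surface tree by \eqref{surf}. Both are excluded. So all factors are elliptic, and Theorem \ref{Hor} applies.

Replace $Y$ with a close simplicial approximation. Reattach the adjacent vertex trees at approximating points, adding short edges if needed. The lengths of the segments $[o',so']$ increase by at most $\eta$. Straighten the map on edges, and collapse the edges with degenerate image.

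The pieces are now the edges and the remaining indecomposable trees. The nodes are the attaching points, the vertices, and the orbit of $o'$. Assign to each piece the member of $\mathcal Y$ containing its image, if there is one. Finally, identify any two pieces that are adjacent to the same node and assigned to the same member. This gives (3).
\end{proof}

A resolution allows us to deform the inclusion of $L$. For each $W$-orbit of members of $\mathcal Y$ that occurs, choose a representative $Y$ containing $o$, with stabilizer $H$. We take $Y=T(\hat A)$ for its own orbit. Choose representatives $z$ of the $H$-orbits of points of $Y$ that carry nodes, and elements $g_z\in W$ with $g_zo=z$. We include $z=o$, with $g_o=1$. Do the same for each $L$-orbit of arc pieces, with $H$ the pointwise stabilizer.

A \emph{deformation} of these data is a morphism $\rho:H\to M$ together with elements $g'_z$, with $g'_o=1$, such that
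\[g_z'^{-1}\rho(s)g'_z=g_z^{-1}sg_z\qquad\text{for all $s\in H$ fixing $z$.}\]
Following $[x_0,lx_0]$, every $l\in L$ is a product of elements of $V$ and of factors $g_z^{-1}sg_{z'}$. Given a deformation of each piece, replace these factors with $g_z'^{-1}\rho(s)g'_{z'}$. The displayed relations are the edge relations of the graph of groups, so this defines a morphism $L\to M$.

\subsection{Reproducing the geometry}

\begin{de}\label{descr}
Let $S\subset W$ be finite, and let $\varepsilon>0$ be rational. Choose hyperbolic elements $v_1,\dots,v_k$ of $M$, with $\ell(v_i)\ll\lambda$, whose axes are the periodic lines meeting some $[o,so]$, $s\in S$, in a length at least $\varepsilon/100$. Let $\Phi$ be the set of $g$ such that some $g[o,so]\cap[o,s'o]$ has length at least $\varepsilon/100$ and lies in no periodic line.

The \emph{description} of $(S,\varepsilon)$ at scale $\lambda$ is the following definable condition on a family $x$ indexed by $S\cup\Phi\cup\{v_i\}$. For all $s,s'\in S$:
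\begin{itemize}
\item the lengths $|x_s|$ and $|s|$ differ by at most $\varepsilon\lambda$;
\item if $g[o,x_so]\cap[o,x_{s'}o]$ has length at least $\varepsilon\lambda$ in $X$, then $g=x_\phi$ for some $\phi\in\Phi$, or $g$ sends the axis of some $x_{v_i}$ to the axis of some $x_{v_j}$.
\end{itemize}
\end{de}

These lists are finite by Lemma \ref{overlap}. If $S$ lies in a strong group, then so does $\Phi$, and we choose the $v_i$ in that group.

We say that a floor is \emph{at scale $\lambda$} in two cases. The first is a letter floor of length $\asymp\lambda$. The second is a centralizer floor on a periodic line through $o$, with $|u^N|\asymp\lambda$, where $u^N$ is rationally independent modulo $V$ of the previous translations along that line.

\begin{prop}\label{lift}
Let $c\subset W$ be finite, and let $L=\la c\ra$. There are a countable strong group $B$ with $A\cap V\le B\le V$, a group $\Gamma$ obtained from $\la A,B\ra$ by finitely many floors at scale $\lambda$, and morphisms $h:L\to\Gamma$ and $\sigma:\Gamma\to M$, such that
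\[\sigma\circ h=\mathrm{id}_L,\qquad\sigma|_A=\mathrm{id}_A,\qquad h(s)=s\ \text{ for } s\in c\cap(A\cup V).\]
Given finitely many descriptions indexed by subsets of $c$, we can also ensure the following in $T$, for each of them and for $s,s'\in S$.
\begin{enumerate}[label=(\alph*)]
\item The distances $d(o,h(s)o)$ and $d(o,so)$ differ by at most $\varepsilon/2$.
\item A periodic line meeting $[o,h(s)o]$ in a length at least $\varepsilon/10$ is the axis of some $h(v_i)$.
\item If $g\in\Gamma$ and $g[o,h(s)o]\cap[o,h(s')o]$ has length at least $\varepsilon/2$, then $g\in h(\Phi)$, or $g$ sends the axis of some $h(v_i)$ to the axis of some $h(v_j)$.
\end{enumerate}
\end{prop}

By (S6), properties (a)--(c) imply that $h$ satisfies the description. They only involve the action of $\Gamma$ on $T(\Gamma)$, since periodic lines are the fixed sets of elements of infinite order.

\begin{proof}
\emph{Step 1: the resolution.} Let $\eta$ be very small compared with each $\varepsilon/c_0$. Let $S'$ consist of the elements $s_1^{-1}s_2$, where $s_1,s_2$ are products of at most two elements of $c$. Apply Proposition \ref{resol} to $L$, $S'$ and $\eta$.

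By Lemma \ref{letters}(a), we may represent each arc piece by $[o,\tau o]$, with $g_z=\tau$ centralizing a thick group. For an $\hat A$-point $z$ of $T(\hat A)$, we choose $g_z\in\hat A$. For another point of $T(\hat A)$, we choose $g_z=a\tau$, where $a\in\hat A$ and $a[o,\tau o]$ is a very short arc fixed by the stabilizer of $z$. Again $\tau$ centralizes the thick group of this arc.

For $s\in S'$, we get a path from $o$ to $so$ of length at most $d(o,so)+2\eta$. It is a concatenation of \emph{old segments} of three kinds: translates of the arcs $[o,\tau o]$, translates of segments between $\hat A$-points, and segments in surface trees.

Finitely many elements of $V$ and $\hat A$ occur in these words. For a suitable countable strong group $B_0$ with $A\cap V\le B_0\le V$, they lie in a group $D_0$ obtained from $\la A,B_0\ra$ by finitely many centralizer floors at scale $\lambda$. We take $B_0$ to contain the elements of $V$ that occur, and the conjugates $g_z^{-1}\Sigma_zg_z$ of the point stabilizers of the surface pieces.

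\medskip\noindent\emph{Step 2: shortening the surfaces.} We treat the surface pieces simultaneously, and write $\Sigma$ for the group of any one of them. Take $\alpha_n$ as in Theorem \ref{short}, with $y=o$.

For each chosen point $z$, there is $a_{n,z}\in\Sigma$ such that $\alpha_n$ is the conjugation by $a_{n,z}$ on $\Sigma_z$, and $a_{n,z}z\to o$. Indeed, if $\Sigma_z$ is larger than the kernel, then $a_{n,z}z$ is the unique fixed point of $\alpha_n(\Sigma_z)$, whose generators move $o$ very little. Otherwise, we use that the centralizer of the kernel has dense orbits. Composing with inner automorphisms, we arrange that $a_{n,o}=1$.

Thus $(\alpha_n,a_{n,z}g_z)$ is a deformation. Let $(\rho,g'_z)$ be a limit of these deformations over $B_0$, $\Sigma$, the $g_z$ and $\lambda$. It takes values in $V$. Let $B\le V$ be a countable strong group containing $B_0$, $\rho(\Sigma)$ and the $g'_z$.

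We claim that there is a morphism $\sigma:B\to M$ such that
\[\sigma|_{B_0}=\mathrm{id},\qquad\sigma\circ\rho=\mathrm{id}_\Sigma,\qquad\sigma(g'_z)=g_z,\qquad\sigma(B\cap E(m))\subset V\ \text{ for every $B_0$-axis $m$}.\]
By saturation, it suffices to consider a finite system of equations with parameters in $B_0$, $\rho(\Sigma)$ and the $g'_z$, having a solution in $B$. Fix a standard $\delta>0$. For some $n$, the system with parameters $(\alpha_n,a_{n,z}g_z)$ has a solution $x$ of length at most $\delta\lambda$.

Apply Proposition \ref{resol} to the group generated by $x$, by the groups $\Sigma$, by the $g_z$ and by the parameters from $B_0$, with these generators as the set $S$. Deform the given orbits of surface pieces by $\alpha_n^{-1}$ and $g_z\mapsto\alpha_n^{-1}(a_{n,z})^{-1}g_z$. This extends to the new points carrying nodes, because $\alpha_n$ is a conjugation on every point stabilizer. Leave the other pieces unchanged.

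By property (3), the resulting morphism sends $\alpha_n(s)$ to $s$ and $a_{n,z}g_z$ to $g_z$. It fixes the parameters from $B_0$, and the entries of $x$ that lie in a group $E(m)$ as above. So it sends $x$ to a solution of the required kind. The claim follows.

By Lemma \ref{below}, $\sigma$ extends to $\la A,B\ra$ by the identity on $A$. Add the floors of $D_0$, and extend $\sigma$ so that it is the identity on $D_0$.

\medskip\noindent\emph{Step 3: twisting.} For each element $\tau$ of Step 1, add a letter $(t_r)$ of the same length, over the same thick group $Q$. Let $\sigma(t_1)=\tau$. Let $\sigma(t_r)\in Z_M(Q)$ send $o$ to the corresponding point of $[o,\tau o]$.

Consider a surface piece $Y$, dual to a geodesic lamination $\Lambda$. Let $\pi$ be the natural map from the universal cover of the orbifold to $Y$. Choose points $x_z\in\pi^{-1}(z)$, on the boundary or at the cone point if $\Sigma_z$ is a boundary or conical subgroup. By Theorem \ref{two}, choose a two-sided simple geodesic $\gamma$ with weight $w$, very close to $\Lambda$.

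Let $m$ be the axis of the image under $\rho$ of the stabilizer of a lift of $\gamma$. It is a periodic line through $o$. Add a centralizer floor on $m$, with $N$ divisible by all standard integers and with $u_m^N$ of length $w$ in $T$. After perturbing $w$, this is a floor at scale $\lambda$. Let $\sigma$ kill all the elements $u_m^{N/k}$.

Since $\gamma$ is two-sided, we can attach to each co-oriented lift $\tilde\gamma$ a conjugate $t_{\tilde\gamma}$ of $u_m^{\pm N}$. This can be done $\rho$-equivariantly, and so that reversing the co-orientation inverts $t_{\tilde\gamma}$. Let $b(x,x')$ be the ordered product of the $t_{\tilde\gamma}$ over the lifts crossed by $[x,x']$. A lift through an endpoint contributes half of its translation. Then
\[s\mapsto b(x_o,sx_o)\rho(s),\qquad g_z\mapsto b(x_o,x_z)g'_z\]
is a deformation of the surface piece.

Let $\Gamma$ be the group obtained after adding all these floors. Deform the other pieces by the identity on their stabilizers, replacing each $\tau$ with its letter $t_1$. This defines $h:L\to\Gamma$. By construction, $\sigma\circ h=\mathrm{id}$. By Proposition \ref{resol}(3), $h$ fixes $c\cap(A\cup V)$.

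\medskip\noindent\emph{Step 4: comparing overlaps.} Each old segment is replaced with a \emph{new segment}, which is a letter, a translate of a segment of $T(D_0)$, or a concatenation of \emph{blocks}. There is one block, of length at most $w$, for each lift $\tilde\gamma$ crossed by the corresponding geodesic $[x,x']$. Consecutive blocks lie on distinct periodic lines, since $\sigma$ sends their stabilizers to groups with distinct axes. So a concatenation of blocks is a geodesic.

Let $o(1)$ denote quantities that tend to zero as the curves $\gamma$ tend to their laminations, the resolution being fixed. The measure of $\Lambda$ has no atoms, so $w=o(1)$. The position of the block of $\tilde\gamma$ in the new segment agrees, up to $o(1)$, with the position of $\pi(\tilde\gamma\cap[x,x'])$ in the old segment. Moreover, the line $\pi(\tilde\gamma)$ meets the old segment in a length $o(1)$. Indeed, a limit of such lifts does not cross $\Lambda$, so the leaves crossing both $\tilde\gamma$ and $[x,x']$ have measure $o(1)$.

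We claim the following.
\begin{equation}\label{transfer}
\text{\parbox{.8\textwidth}{If $g\in\Gamma$ maps an arc of a new segment into a new segment, then $\sigma(g)$ maps the corresponding old arcs to each other, up to $o(1)$.}}
\end{equation}

Letters overlap no other kind of segment. Two translates of a letter overlap only through its thick group, so \eqref{transfer} is clear for them.

Blocks do not overlap translates of $T(D_0)$. Otherwise $m$ would be $\Gamma$-conjugate to a $B_0$-axis. Applying $\sigma$, the line $\pi(\tilde\gamma)\subset Y$ would be periodic.

Consider two segments of $T(D_0)$. By (S6) and (S1), either $g\in D_0$, or $g\in D_0eD_0$ with $e\in\Gamma\cap E(m')$ for a $B_0$-axis $m'$ carrying the overlap. By Theorem \ref{comb}, we may take $e\in B$. Then $\sigma(e)$ lies in $V\cap E(m')$, and acts on this line as $e$ does. So \eqref{transfer} holds in this case.

Finally, suppose that $g$ sends blocks to blocks. Then $\sigma(g)$ sends the corresponding lines $\pi(\tilde\gamma)$ to each other. The bridge between the lines of two distant blocks is, up to $o(1)$, the corresponding arc of the old segment. This proves \eqref{transfer}.

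Take $g=1$ in \eqref{transfer}. A new path backtracks only where the old one does, up to $o(1)$. So $d(o,h(s)o)=d(o,so)+O(\eta)$ for $s\in S'$, which gives (a). It follows that each element of $h(c)$ moves the points of the new geodesics as the corresponding element of $c$ moves the old ones, up to $O(\eta)$. Also, \eqref{transfer} holds for arcs of these geodesics, with error $O(\eta)$.

Consider a line as in (b). Blocks are short and letters are not periodic, so this line is the axis of a $\Gamma$-conjugate $e$ of a hyperbolic element of $B_0$. The element $\sigma(e)$ has infinite order and infinitesimal translation length. By \eqref{transfer}, it nearly fixes the corresponding old arc. So its axis is that of some $v_i$. Then $h(v_i)$ nearly fixes the new arc, and Lemma \ref{near} shows that it has the same axis as $e$. This proves (b).

Let $J$ be an overlap as in (c). By (b), we may assume that $J$ has no periodic subarc of length $\varepsilon/10$. By \eqref{transfer}, $\sigma(g)$ produces an old overlap of length at least $\varepsilon/4$. Suppose that this overlap lies in a periodic line. Then some $h(v_j)$ and $gh(v_i)g^{-1}$ both nearly fix $J$, so they have the same axis, and we are done.

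Otherwise $\sigma(g)\in\Phi$. The element $e=g\,h(\sigma(g))^{-1}$ lies in $\ker\sigma$, and moves the points of $J$ by $O(\eta)$. The group $\ker\sigma$ is torsion-free, because finite subgroups of $\Gamma$ are $\Gamma$-conjugate into $G$. So if $e\neq1$, it translates along most of $J$. Its translation length in $T$ is positive, by our assumption on $J$. A power of $e$ then shifts $J$ by about $\varepsilon/10$, although $\sigma$ kills it. This contradicts \eqref{transfer}. Hence $g\in h(\Phi)$.
\end{proof}

\section{Strong subgroups are elementary}\label{sec-elem}

In this section we prove Theorem \ref{elem}. We begin with a restricted class of formulas.

\subsection{Basic formulas}

A formula is \emph{basic} if it is a conjunction of equations, inequations, and statements of the following two kinds about words in the variables and parameters.
\begin{enumerate}[label=(B\arabic*)]
\item The words $w,w'$ are hyperbolic, and their axes lie in different $M$-orbits.
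\item The words $w_1,w_2,w_1',w_2'$ are hyperbolic, and $w_1,w_2$ have distinct axes. Every element sending the axes of $w_1,w_2$ to those of $w'_1,w'_2$ belongs to a given finite list of words.
\end{enumerate}
These are formulas in the language of groups, since equality of axes is expressed by the commutation of $q$-th powers. They are preserved by isomorphisms between closed groups. Conversely, let $C$ be closed, and let $j:C\to M$ fix $G$ and preserve all the basic formulas true in $C$. Then $j$ is an embedding, and $j(C)$ is closed.

\begin{lemme}\label{special}
Let $\Gamma$ be closed, and let $\sigma:\Gamma\to M$ be a morphism fixing $G$. Let $L$ be a group and $h:L\to\Gamma$ a morphism such that $\sigma\circ h$ sends a tuple $l$ to a solution of a basic formula $\theta$. Assume that $L$ satisfies the equations of $\theta$, and those commutation relations between $q$-th powers that make the listed words in \emph{(B2)} send axes to axes in this solution. Then $h(l)$ satisfies $\theta$.
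\end{lemme}

Here parameters are treated as variables. The assumption is automatic when $\sigma\circ h$ is injective. In general we add these finitely many relations to $\theta$, without further mention.

\begin{proof}
Inequations pull back under $\sigma$. If (B1) failed for $h(l)$, there would be a conjugator in $\Gamma$, and its image under $\sigma$ would contradict (B1) for $\sigma h(l)$.

Let $g$ be a conjugator as in (B2) for $h(l)$. Then $g\in\Gamma$, and $\sigma(g)=\sigma h(w)$ for a listed word $w$. The element $g^{-1}h(w)$ stabilizes two distinct axes, so it has finite order. It lies in $\ker\sigma$, so it is trivial.
\end{proof}

\begin{prop}\label{basic}
Let $A$ be a countable strong group. A basic formula $\theta(x,p)$ with parameters in $A$ that has a solution in $M$ has a solution in $A$.
\end{prop}

\begin{proof}
Every finite subset of $\bar A$ lies in a countable tower over $A$. By Lemma \ref{elim}, we may replace $A$ with $\bar A$, and so assume that $A$ is full, though no longer countable. This has two consequences. First, $A$ contains the centralizer of each of its infinite subgroups. Second, a finitely generated subgroup of $A$ that is conjugate into some $M_\cc$ is conjugate into $M_\cc$ by an element of $A$. For finite subgroups, this is (S4). For the others, it holds because every point of an $A$-axis $m$ is within $O(|m|)$ of an $A$-point.

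Let $L$ be generated by $p$ and a solution. By a \emph{solution} we now mean a morphism $h:L\to M$ that fixes $p$ and satisfies $\theta$.

A \emph{state} is a solution $h$ together with a finite bipartite splitting of $L$, with finitely generated vertex and edge groups. Its vertices are called \emph{fixed} or \emph{free}. We require that $h$ maps each fixed vertex group into a conjugate of $A$, and that a fixed vertex group containing $p$ is mapped into $A$. The splitting $\la p\ra\ast_{\la p\ra}L$ gives a first state.

Choose generators of the free vertex groups. The \emph{size} $\nu$ of a state is the maximum, over the free vertices, of the minimal displacement in $X$ of the images of these generators. The solutions that agree with $h$ up to conjugacy on each fixed vertex group form a definable set. We always choose $h$ of minimal size in this set.

Let $k$ be the number of scales $\gg\nu$ among the translation lengths of the images of the fixed vertex groups. It is bounded, by Lemma \ref{rank}. We take a state for which $k$ is largest, and show that $\nu$ is finite and that there is a solution in $A$.

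Write $V=V_\nu$ and $W=W_\nu$, with $W=G$ if $\nu$ is finite. The morphism $h$ is given by morphisms of the fixed vertex groups to $A$, by morphisms of the free vertex groups to $W$, and by one element $g_e$ for each edge $e$. Choose $a_e\in A$ conjugating the copy of the edge group in $A$ to a subgroup $H_e$ of $A\cap W$. We choose $H_e\le G$ if it is finite, and $H_e\le V$ whenever this is possible. Then
\[g_e=a_ez_ew_e,\qquad\text{with } w_e\in W\text{ and } z_e\in Z_M(H_e).\]

If $H_e$ is infinite, or if $Z_G(H_e)$ is virtually cyclic, then $z_e\in A$ and we absorb it in $a_e$. Otherwise, let $Q_e\ge H_e$ be the pointwise stabilizer of the minimal subtree of $Z_G(H_e)$. This group is thick, and its centralizer has finite index in $Z_G(H_e)$. After changing $w_e$, we may assume that $z_e\in Z_M(Q_e)$.

Let $A_1\le A$ be a countable strong group containing the $a_e$ and the images of the fixed vertex groups. If $\nu$ is finite, replace each remaining $z_e$ with a $Q_e$-letter. By Lemma \ref{special}, this gives a solution in a tower over $A_1$. By Lemma \ref{elim}, there is a solution in $A_1$.

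Assume now that $\nu$ is infinite. Let $c\subset W$ consist of the $w_e$, and of generators of the $H_e$ and of the images of the free vertex groups. Apply Proposition \ref{lift} to $c$ at scale $\nu$. Use the strong group $A_1\cap V$ if all the $H_e$ lie in $V$, and $A_1$ otherwise. In both cases the resulting morphism fixes the $H_e$.

In the first case, transfer the floors from $B$ to $\la A_1,B\ra$, choosing new letters and new exponents with the same residues. The morphism $\sigma$ extends to this group by the identity on $A_1$, by Lemma \ref{below}.

In both cases, also add a $Q_e$-letter for each remaining $z_e$, and let $\sigma$ send it to $z_e$. We obtain a morphism $\tilde h$ from $L$ to a finite tower over $\la A_1,B\ra$. It is unchanged on the fixed vertex groups up to conjugacy, and $\sigma\circ\tilde h=h$. By Lemma \ref{special}, it is a solution.

Eliminate the floors with Lemma \ref{elim}, keeping the finitely many relations of the graph of groups. We get a solution $h'$ with values in $\la A,V\ra$, which still agrees with $h$ up to conjugacy on the fixed vertex groups.

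Suppose that all the $H_e$ lie in $V$. Then the free vertex groups were sent into floors over $B$. The elimination replaces these floors with elements of $B$. So $h'$ has size $\ll\nu$, which contradicts minimality.

So some $H_e$ is not conjugate into $V$. By Serre's lemma, it contains an element with translation length of scale $\nu$. By Lemma \ref{below}, $\la A,V\ra=A\ast_{A\cap V}V$, and $L$ acts on the Bass--Serre tree of this amalgam through $h'$. Since $L$ is finitely presented, this action is resolved by a finite splitting with finitely generated vertex and edge groups. We can arrange that the old fixed vertex groups lie in vertex groups mapping to vertices of type $A$.

Declare the vertices of type $A$ fixed, and the others free. This is a state of size $\ll\nu$. All the scales counted by $k$ are still counted, and so is $\nu$. This contradicts the maximality of $k$.
\end{proof}

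\subsection{Finitely many scales}

\begin{prop}\label{towers}
Let $A$ be a countable strong group, and let $c$ be a finite tuple in $M$. Let $\Theta$ be the conjunction of a basic formula over $A$ satisfied by $c$, and of finitely many descriptions of subtuples of $c$. Then $\Theta$ has a solution in a countable tower over $A$. If $A\le M_\cc$ and the scales of the descriptions lie in $\cc$, the tower can be chosen in $M_\cc$.
\end{prop}

\begin{proof}
We use induction on the number of scales. If there is none, this is Proposition \ref{basic}. Let $\lambda$ be the largest scale, and write $V,W$ for $V_\lambda,W_\lambda$. We may replace $A$ with a countable tower over it at any time.

Choose a countable strong group $B_1\le W$ containing $A\cap W$ and all the described subtuples. Apply Proposition \ref{basic} to $\la A,B_1\ra$, keeping these subtuples as parameters. We may thus assume that $c$ lies in $\la A,B_1\ra$. By Lemma \ref{below}, we may also assume that this group is $A\ast_{A\cap W}B_1$.

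Write $c$ as a tuple of words in elements of $A$ and in a finite tuple $c'\subset B_1$ containing the described subtuples. Enlarge $c'$ so that the equations of the basic formula follow from relations in $A$, relations in $\la c'\ra$, and the identification of the entries of $c'$ that lie in $A$.

Apply Proposition \ref{lift} to $c'$ and to the descriptions at scale $\lambda$. We get $B$, $\Gamma$ and $h$. By Lemma \ref{special}, the tuple obtained from $c$ by applying $h$ to $c'$ satisfies the basic formula. It satisfies the descriptions at scale $\lambda$. The subtuples described at lower scales lie in $V$, so they are unchanged. Enlarging $A$ again, we assume that $A$ is $B$-full. Put $K=A\cap V$.

We now vary $B$. Let $j:B\to V$ fix $K$ and preserve all basic formulas. Then $j(B)$ is closed, and $A$ is $j(B)$-full. By Lemma \ref{below}(a), the group $\la A,j(B)\ra$ is $o(\lambda)$-strong, and $j$ extends to an isomorphism $\la A,B\ra\to\la A,j(B)\ra$ fixing $A$.

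Keep the letters of $\Gamma$. For each centralizer floor with generator $u^N$, take an element $j(u)^{N'}$, where $N'$ has the residues of $N$ and $j(u)^{N'}$ has the same translation length in $T_\lambda$ as $u^N$. By Lemma \ref{floors}, these data generate a closed and $o(\lambda)$-strong group $\Gamma'$, isomorphic to $\Gamma$ over $A$. By the last part of Theorem \ref{comb}, the isomorphism induces an isometry $T_\lambda(\Gamma)\to T_\lambda(\Gamma')$.

Hence the image of our tuple in $\Gamma'$ satisfies the basic formula. It also has properties (a)--(c) of Proposition \ref{lift}, so it satisfies the descriptions at scale $\lambda$.

The conditions imposed on $j$ and on the exponents $N'$ are countably many definable conditions. By saturation, finitely many suffice. So there are a finite tuple $b\subset B$ and a basic formula $\theta'$ over $K$, satisfied by $b$, with the following property. For every solution $b'\subset V$ of $\theta'$, and all exponents $N'$ chosen as above, the corresponding words satisfy the basic formula and the descriptions at scale $\lambda$. We include in $b$ the subtuples described at lower scales.

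By induction, there is a solution $b'$ of $\theta'$ and of the lower descriptions in a countable tower $(B_\alpha)$ over $K$, contained in $V$. By Lemma \ref{below}(b), each group $\la A,B_\alpha\ra$ is strong and meets $V$ in $B_\alpha$. So these groups form a tower over $A$. Add the letters of $\Gamma$, which are still transverse, and the centralizer floors given by the exponents $N'$. The resulting tower contains a solution of $\Theta$. All the floors that we added are generated by elements of $W$, which gives the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{elem}}

\begin{lemme}\label{limit}
Let $C$ be a countable strong group. Let $j:C\to M$ fix $G$, preserve all basic formulas, and satisfy the descriptions of all pairs $(S,\varepsilon)$ with $S\subset C\cap W_\lambda$, at all scales $\lambda$ of elements of $C$. Then $j$ is an isomorphism onto a strong group.
\end{lemme}

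\begin{proof}
The map $j$ is an embedding with closed image $C'$. The ratio $|j(c)|/|c|$ is infinitely close to $1$ whenever $|c|$ is infinite. So $j$ induces isometries $T_\lambda(C)\to T_\lambda(C')$, which gives (S4) and (S5).

Let $g\notin C'$ make $T_\lambda(C')$ overlap itself, and let $z$ be a point of the overlap. Choose very short segments between $C'$-points near $z$ and near $g^{-1}z$ that overlap under $g$, and translate them to $o$. Their description gives a periodic line $m$ passing very close to $z$, such that $m$ and $g^{-1}m$ are $C'$-axes. Moreover, $m$ is the axis of some $j(v)$ with $\ell(v)\ll\lambda$. By (S2), $m$ does not depend on the choices. So it contains the overlap, and (S6) holds.

Let $m$ be a $C$-axis, and let $m'$ be the corresponding $C'$-axis. By (S3), we may assume that $d(o,m)\in O(|m|)$. If $|m|$ is finite, then $m$ is a $G$-axis and $m'=m$. Otherwise, put $\lambda=|m|$. No hyperbolic element of $C$ fixes $m$ in $T_\lambda$. By the previous paragraph, $E(m')\cap W_\lambda$ lies in $C'$. So $j$ maps $E(m)\cap W_\lambda$ onto $E(m')\cap W_\lambda$. Hence $|m'|\asymp|m|$ and $j(u_m)=u_{m'}^{\pm1}$. Purity passes from $C$ to $C'$, which gives (S7).

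In particular, $j$ preserves the scales of lengths, of translation lengths and of periods. These determine, up to $\lesssim$, all the quantities in (S1) and (S3). So these axioms pass to $C'$ as well.
\end{proof}

We now prove, by induction, that every formula is invariant. This is clear for atomic formulas and for Boolean combinations. Suppose that $\psi(x,y)$ is invariant. It suffices to prove the following: if $A$ is countable and strong, $p\subset A$, and $\psi(x,p)$ has a solution $c$ in $M$, then it has a solution in $A$.

Let $C$ be a countable strong group containing $A$ and $c$. If $j:C\to M$ fixes $A$ and satisfies the hypotheses of Lemma \ref{limit}, then $\psi(j(c),p)$ holds, by invariance. These hypotheses are countably many definable conditions on $j$. By saturation, finitely many of them imply $\psi(j(c),p)$. By Proposition \ref{towers}, these conditions have a solution in a countable tower over $A$. So this tower contains a solution of $\psi(x,p)$. By Lemma \ref{elim}, so does $A$.

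Thus all formulas are invariant, and every countable strong group satisfies the Tarski--Vaught test. An arbitrary strong group is a directed union of countable ones, so it is elementary too. \qed

\section{Stability}

\subsection{Proof of Theorem \ref{amalg}}

Let $P=\bar A$ and $\cc=\Z$. Since $P$ is full, an element sending a $P$-axis to a $P$-axis lies in $P$, by (S1). So distinct translates of $T_\lambda(P)$ share no arc.

The group $P$ is a union of at most $\kappa$ definable sets. Indeed, it is obtained from $A$ in countably many steps, by taking products and by adjoining the stabilizers of axes. Both operations preserve definability.

Call \emph{object} a set $gPo$ with $g\notin P$, or an axis that is not a $P$-axis. An object $\xi$ shares no arc with the trees of $P$ at scales $\gg|\xi|$, so Remark \ref{transv} applies to it. Both $Po$ and $\xi$ are unions of at most $\kappa$ definable sets, and the distance between two definable sets is attained. Hence there is a family of at most $\kappa$ pairs $(z_\alpha,z'_\alpha)\in Po\times\xi$ whose distances are coinitial among all such distances. We draw two conclusions.

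\smallskip
\emph{There is a point $y\in Mo$ as in \emph{(H4)}.} This is clear if the numbers $d(z,z')+|\xi|$ have a least scale. Otherwise, we may assume that the scales of $d(z_\alpha,z'_\alpha)$ strictly decrease along a well-ordered index set. By Remark \ref{transv}, the conditions $d(y,z_{\alpha+1})\le d(z_\alpha,z'_\alpha)$ are finitely satisfiable in $\xi$. By saturation they have a solution, which we take on $\xi$ if $\xi$ is an axis. A nearby point of $Mo$ is as required.

\smallskip
\emph{If $\xi$ adheres to a $\dd$-gap of $P$, then no $P$-axis adheres to it, and its stabilizer in $P$ is finite.} By Remark \ref{transv}, $\xi$ adheres to only one gap, and this gap is the limit of the points $z_\alpha$. Suppose that a $P$-axis $m$ adheres to it. By saturation, some point of $m$ is a limit of the $z_\alpha$ modulo $\dd$. Since $P$ is full and $|m|\in\dd$, this point is a $P$-point modulo $\dd$, a contradiction. The axis of a hyperbolic element fixing the gap would adhere to it. So the stabilizer is a torsion group.

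\smallskip
We now construct $R$ as the union of a countable chain of countable strong groups containing $b$. At each stage, we add the following elements for the current group $R'$.
\begin{itemize}
\item For each $R'$-axis that is conjugate to a $P$-axis, we add a conjugator. For each common axis $m$ of $R'$ and $P$, we add $p\in P$ such that $d(po,m)\in O(|m|)$.
\item For each translate $gT_\lambda(P)$ that shares an arc with $T_\lambda(R')$, we add one such $g$. There are countably many of these translates. Indeed, $R'$ has countably many scales and segments, and a real segment contains only countably many arcs with disjoint interiors.
\item For each $R'$-object, we add an element giving the point $y$ above. If the least scale of distance exists, we add elements of $P$ attaining it.
\item For each pair $\xi,\xi'$ of $R'$-objects such that $\xi$ adheres to a gap, we add the finitely many $p\in P$ such that $p\xi'$ adheres to this gap.
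\end{itemize}

Hypothesis (H1) holds for $(P,R)$, with $B=G$. The first two items, together with the fullness of $P$, give (H2) and (H3). The last two items give (H4) and (H5). By Theorem \ref{comb}, the group $\la P,R\ra=P\ast_{P\cap R}R$ is strong. \qed

\subsection{Proof of Theorem \ref{main}}

Every set of size $\kappa$ in a model of the theory of $G$ embeds elementarily in $M$, and then lies in a strong group $A$ of size $\kappa$. All the types over $A$ are realized in $M$. We show that there are at most $\kappa$ of them.

To a finite tuple $b$, associate a group $R$ as in Theorem \ref{amalg}, together with an enumeration of $K=\bar A\cap R$. We record two invariants.

The first is the isomorphism type over $G$ of $R$, with the tuple $b$ and the enumeration of $K$. Since $R$ is countable, there are at most $2^{\aleph_0}=\kappa$ possibilities.

The second is the type over $A$ of the enumeration of $K$. The group $K$ lies in a tower over $A$ made of a sequence of centralizer floors. Each floor is determined up to isomorphism by an element of the previous stage and by a family of residues. So there are at most $\kappa^{\aleph_0}=\kappa$ isomorphism types over $A$ of such towers with a marked sequence. By Theorem \ref{elem}, the isomorphism type determines the type of the sequence over $A$. Hence there are at most $\kappa$ possibilities here too.

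Suppose that $b$ and $b'$ have the same two invariants. By homogeneity, some automorphism of the group $M$ fixes $A$ and sends the enumeration of $K$ to that of $K'$. It preserves $\bar A$, whose definition is purely algebraic. Together with the isomorphism $R\to R'$, it defines an isomorphism
\[\bar A\ast_KR\longrightarrow\bar A\ast_{K'}R'\]
that fixes $A$ and sends $b$ to $b'$. Both groups are strong. By Theorem \ref{elem}, the tuples $b$ and $b'$ have the same type over $A$.

So there are at most $\kappa$ types over every set of size $\kappa$, and $G$ is stable. \qed

\end{document}
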